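\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\R{{\mathbf R}}
\newcommand\Sch{{\mathcal S}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cJ{{\mathcal J}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\cP{{\mathcal P}}
\newcommand\cR{{\mathcal R}}
\newcommand\cX{{\mathcal X}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\la{\lambda}
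\newcommand\eps{\varepsilon}
\newcommand\pa{\partial}
\newcommand\av[1]{[\![#1]\!]}
\newcommand\ip[1]{\langle #1\rangle}
\newcommand\tw{\widetilde w}
\newcommand\tv{\widetilde v}
\newcommand\Err{\mathrm{Err}}
\newcommand\Rem{\mathrm{Rem}}
\newcommand\Id{\mathrm{Id}}
\newcommand\vol{\mathrm{vol}}
\newcommand\ureg{u_{\mathrm{reg}}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Blow-up along minimal submanifolds]{Pseudo-conformal blow-up along minimal submanifolds for the focusing NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing cubic and quintic Schr\"odinger equations on a Riemannian manifold of any dimension, with a potential and an inhomogeneous nonlinearity. Let $\Sigma$ be a closed submanifold such that the nonlinearity is mass-critical in the directions normal to $\Sigma$. We prove that the ground state can collapse onto $\Sigma$ at the pseudo-conformal rate if and only if $\Sigma$ is a minimal submanifold, the volume being weighted by the inhomogeneity. No symmetry, analyticity, stability or nondegeneracy is assumed. As a consequence, on every closed manifold of dimension between $2$ and $7$ the quintic equation has a solution that concentrates its entire mass on a hypersurface, at a rate which the virial identity forbids in Euclidean space. The main step is a Carleman estimate for the linearized equation, which overcomes the transverse instability of the ground state.
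\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem and main results}
The subject of this paper is finite time blow-up for
\begin{equation}\label{NLS}
i\pa_t u+\Delta u-V(x)u+g(x)|u|^{4/d}u=0,\qquad x\in M .
\end{equation}
Here $d\in\{1,2\}$, and $(M,h)$ is a smooth complete Riemannian manifold of dimension $n\ge d$ with bounded geometry, for instance a closed manifold, $\R^n$, or hyperbolic space. The coefficients $g$ and $V$ are real and belong to $C^\infty_b(M)$. The Cauchy problem is locally well posed in the algebra $H^m(M)$, $m>n/2$, and the mass $\|u\|_{L^2}^2$ is conserved. We write $p=1+4/d$ and $f(u)=|u|^{4/d}u$.

Let $Q$ be the positive radial decaying solution of $\Delta Q-Q+Q^{p}=0$ on $\R^d$. It satisfies
\begin{equation}\label{poho}
\|\nabla Q\|_{L^2}^2=\frac d2\|Q\|_{L^2}^2,\qquad \int Q^{p+1}=\Big(1+\frac d2\Big)\|Q\|_{L^2}^2 .
\end{equation}
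When $M=\R^d$, $g=1$ and $V=0$, the equation is mass-critical and has the pseudo-conformal solutions
\begin{equation}\label{Sflat}
\frac{1}{(ct)^{d/2}}\,Q\Big(\frac{x}{ct}\Big)\,e^{i\frac{|x|^2}{4t}-\frac{i}{c^2t}},\qquad c>0 .
\end{equation}
Up to symmetries, these are the only $H^1$ solutions of least mass that blow up in finite time \cite{We83,Me93}. Bourgain and Wang \cite{BW97} showed that a regular part, flat at the singular point, can be added to them.

How much of \eqref{Sflat} survives when the geometry or the coefficients are changed? In the mass-critical case $n=d$ this question has been much studied. Flat tori and domains were treated in \cite{OT90,BGT03}. Banica, Carles and Duyckaerts \cite{BCD11} allowed a general potential and a coefficient $g$ whose gradient and Hessian vanish at the blow-up point. They deduced the existence of pseudo-conformal blow-up on some noncompact surfaces of revolution, and raised the problem of curved compact geometries. Rapha\"el and Szeftel \cite{RS11} obtained existence and uniqueness at a nondegenerate maximum of $g$, and Boulenger \cite{Bo12} adapted their method to a Riemannian setting.

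We are mainly interested in the case $n>d$. The equation is then mass-supercritical, and for $n\ge d+3$ it is energy-supercritical. The natural counterpart of \eqref{Sflat} is a solution that concentrates on a submanifold of codimension $d$. Solutions blowing up on a fixed circle or sphere, at the slower log-log rate, were constructed in \cite{Ra06,RS09,HR11,Zw11}, and by Godet \cite{Go13} on surfaces of revolution; see also the recent preprint \cite{ring26}. Rings that shrink to a point were found in \cite{MRS14,HPR15}. Each of these constructions uses a symmetry to eliminate the tangential variables.

Two facts stand in the way of a general pseudo-conformal construction. First, on $\R^n$ with $n>d$, $g=1$ and $V=0$, the virial identity implies that a solution of finite variance on $(0,T]$ satisfies
\begin{equation}\label{merle}
\int_0^T t\,\|\nabla u(t)\|_{L^2}^2\,dt<\infty .
\end{equation}
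This observation of Merle (see the introduction of \cite{MRS14}) excludes the rate $1/t$. Second, $Q$ is exponentially unstable under perturbations that depend on the tangential variables \cite{ZR74,RT09}. At scale $t$, such perturbations can be amplified by a factor $e^{C/t}$.

We show that the first obstruction is a geometric one, and that the second does not prevent existence. Throughout, $\Sigma\subset M$ is a smooth, compact, connected, embedded submanifold without boundary, of codimension $d$, on which $g>0$. Its normal bundle $T^\perp\Sigma$ need not be trivial. Set
\[
d\mu=g^{-d/2}\,d\vol_\Sigma .
\]
We call $\Sigma$ \emph{$g$-minimal} if it is a critical point of the weighted volume $\mu(\Sigma)$, that is, if its mean curvature vector satisfies
\begin{equation}\label{minimal}
\vec H+\frac d2\,\nabla^\perp\log g=0 .
\end{equation}
For constant $g$ these are the usual minimal submanifolds. The second variation of $\mu(\Sigma)$ defines the Jacobi operator $\cJ$, a self-adjoint elliptic operator on normal vector fields with finitely many negative eigenvalues. We write points near $\Sigma$ as $x=\exp_\sigma z$, with $\sigma\in\Sigma$ and $z\in T_\sigma^\perp\Sigma$. We denote by $\rho$ the distance to $\Sigma$, and by $\vartheta_0(\rho)$ a smooth cutoff, equal to $1$ near $\Sigma$ and supported in a thin tube.

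\begin{theorem}\label{main}
Let $\Sigma$ be $g$-minimal, and let $c>0$ satisfy
\begin{equation}\label{nonres}
-l(2l-1)c^2\notin\operatorname{Spec}\cJ\qquad\text{for all integers }l\ge1 .
\end{equation}
Let $m>n/2$ be an integer with $m\ge2$, and let $u^*\in H^\infty(M)$ vanish to infinite order on $\Sigma$. Set
\[
S_\Sigma(t,x)=\frac{\vartheta_0(\rho)}{g(\sigma)^{d/4}(ct)^{d/2}}\,Q\Big(\frac{z}{ct}\Big)\,e^{i\frac{\rho^2}{4t}-\frac i{c^2t}} .
\]
Then \eqref{NLS} has a solution $u\in C((0,T];H^m(M))$, for some $T>0$, such that
\begin{equation}\label{asympt}
\begin{aligned}
\|u(t)-S_\Sigma(t)-u^*\|_{H^k}&\le Ct^{1-k}\qquad(0\le k\le m),\\
\|u(t)-S_\Sigma(t)-u^*\|_{L^\infty}&\le Ct^{1-d/2}.
\end{aligned}
\end{equation}
Outside any neighborhood of $\Sigma$, $u(t)$ converges to $u^*$ in $H^m$ as $t\to0^+$.
\end{theorem}

In particular the blow-up set is exactly $\Sigma$, and as $t\to0^+$,
\begin{equation}\label{conseq}
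|u(t)|^2d\vol\rightharpoonup\|Q\|_{L^2}^2\,d\mu+|u^*|^2d\vol,\qquad
\|\nabla u(t)\|_{L^2}\sim\frac{\mu(\Sigma)^{1/2}\|\nabla Q\|_{L^2}}{ct}.
\end{equation}
For $u^*=0$, the whole mass ends up on $\Sigma$.

\begin{remark}
If $\Sigma$ is stable, meaning $\cJ\ge0$, then \eqref{nonres} holds for every $c>0$. Otherwise it fails only along a sequence of speeds tending to $0$. So the theorem applies to \emph{every} $g$-minimal $\Sigma$, whether or not $\cJ$ has a kernel.
\end{remark}

Minimality is also necessary. This remains so if we allow faster rates, a moving center, and a scale and a phase that vary along $\Sigma$.

\begin{theorem}\label{converse}
Let $m$ be as above, and let $u\in C((0,T];H^m(M))$ be a solution of \eqref{NLS} of the form
\begin{equation}\label{decomp}
u(t,x)=\frac{\vartheta_0(\rho)\,e^{i\gamma(t,\sigma)}}{g(\sigma)^{d/4}\big(\ell(\sigma)\la(t)\big)^{d/2}}\,
Q\Big(\frac{z-\xi(t,\sigma)}{\ell(\sigma)\la(t)}\Big)+\widetilde u(t,x).
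\end{equation}
Here $\la$ is continuous with $0<\la(t)\le Ct$, $\ell\in C^1(\Sigma)$ is positive, $\gamma(t)\in C^1(\Sigma)$ is real, and $\xi(t)$ is a $C^1$ normal field. Assume that as $t\to0^+$, $\xi(t)\to0$ in $C^1$, $\la(t)\nabla\gamma(t)$ converges uniformly, and
\[
\la(t)^2\Big(\|\nabla\widetilde u(t)\|_{L^2}^2+\|\widetilde u(t)\|_{L^{p+1}}^{p+1}\Big)\longrightarrow0 .
\]
Then $\Sigma$ is $g$-minimal, $\ell$ is constant, and $\la\nabla\gamma\to0$.
\end{theorem}

The solutions of Theorem~\ref{main} have the form \eqref{decomp}. Thus \emph{$\Sigma$ carries a pseudo-conformal collapse of the ground state if and only if it is $g$-minimal.}

\begin{remark}
If $n=d$, then $\Sigma$ is a point and \eqref{minimal} says that it is a critical point of $g$. This is the setting of \cite{BCD11,RS11,Bo12}. The proof covers it, but our contribution is the case $\dim\Sigma\ge1$.
\end{remark}

\begin{remark}
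The two theorems form a blow-up analogue of the conjecture of Ambrosetti, Malchiodi and Ni \cite{AMN03} on semiclassical standing waves concentrating along weighted minimal submanifolds; see \cite{dPKW07,MSY15}, and \cite{MM04,MM07} for the Neumann problem. In those works the semiclassical parameter has to stay away from a sequence of resonant values. Here its role is played by the scale $ct$, which passes through all the resonances.
\end{remark}

We do not study uniqueness, nor the speeds excluded by \eqref{nonres}. The solution and the time $T$ may depend on $m$. The restriction $d\le2$ makes $f$ a polynomial in $(u,\bar u)$, which lets us work at high regularity.

\subsection{Strategy of the proof}
A ground state of width $\la$ spread along $\Sigma$ behaves like a membrane with tension of order $\la^{-2}$. Unless \eqref{minimal} holds, this tension produces an acceleration at least of order $t^{-2}$, hence an infinite displacement. This is the content of Theorem~\ref{converse}.

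For Theorem~\ref{main}, we first build an approximate solution $U$ with error $O(t^\infty)$. As in \cite{RS11}, the modulation parameters are chosen order by order so as to meet solvability conditions. Here these conditions are elliptic equations on $\Sigma$: the Laplacian determines the phase, and the Jacobi operator determines the position.

An error $O(t^\infty)$ is still too large for a linearized flow that grows like $e^{C/t}$. So we cannot solve the Cauchy problem from the blow-up time, as is done in \cite{BW97,BCD11,RS11,MRS14}. Instead we construct a right inverse of the linearized operator, losing only a fixed power of $t$. Following the classical approach to solvability \cite{Ho63}, we get it by duality from a Carleman estimate, here with weight $t^N$.

The Carleman estimate starts from a mixed energy--virial functional $\cH$ of the kind used in \cite{RS11}. In our setting $\cH$ has about $t^{-\dim\Sigma}$ negative directions. Two observations compensate for this.
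\begin{enumerate}
\item After adding the time derivative of an explicit product of two modes, $\cH$ becomes nonnegative at all tangential frequencies, up to a small error (Lemma~\ref{coer}). Hence $\cH$ is almost nonnegative on average in time.
\item The corrected form degenerates at the frequency where the transverse instability ends. That frequency is controlled by the derivative of $\cH$, which contains the tangential gradient with a favorable sign. This is a dynamical version of the monotonicity of the resonant eigenvalues used in \cite{MM04}.
\end{enumerate}

\subsection{Application to NLS on closed manifolds}
Take $g=1$ and $V=0$. Every closed surface contains a simple closed geodesic (see \cite{Gr89} for the sphere). Every closed manifold of dimension $3\le n\le7$ contains a smooth closed embedded minimal hypersurface \cite{Pi81,SS81}. In a closed manifold that is not simply connected, a shortest noncontractible loop is a simple closed geodesic. Theorem~\ref{main} with $u^*=0$ therefore gives the following.

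\begin{corollary}
Let $M$ be a closed Riemannian manifold. Consider either the quintic equation with $2\le n\le7$, or the cubic equation with $n=3$ and $\pi_1(M)\ne0$. Then there is a classical solution such that $t\|\nabla u(t)\|_{L^2}$ has a finite positive limit as $t\to0^+$, and whose entire mass concentrates uniformly on a minimal hypersurface, respectively on a closed geodesic. In particular \eqref{merle} fails on $M$.
\end{corollary}

\begin{example}
The energy-critical quintic equation on $\mathbf S^3$ has such solutions along embedded surfaces of every genus \cite{La70}. On a flat three-torus, it has one along each connected closed embedded minimal surface.
\end{example}

\begin{example}
Any compact $\Sigma\subset\R^n$ as above is $g$-minimal for some positive $g$ equal to $1$ outside a compact set, since \eqref{minimal} only prescribes the normal derivative of $\log g$. So every smooth knot in $\R^3$ carries pseudo-conformal blow-up for some inhomogeneous cubic equation. None does for the homogeneous equation, in the sense of Theorem~\ref{converse}.
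\end{example}

\subsection{Structure of the paper}
Theorem~\ref{converse} is proved in \S\ref{sec:nec}. The modulated variables are set up in \S\ref{sec:mod}, where Theorem~\ref{main} is reduced to two statements. The coercivity lemma is proved in \S\ref{sec:lin}, and the approximate solution is built in \S\ref{sec:tune}. The Carleman estimate occupies \S\ref{sec:carl}, and \S\ref{sec:fix} concludes. The appendix contains a regularity lemma.

We write $\|\cdot\|$ for $L^2$ norms. All scalar products are real: $(v,w)=\re\int v\bar w\,dy$ on $\R^d$ or on a fiber of $T^\perp\Sigma$, and $\ip{\cdot,\cdot}$ on $M$, $(\Sigma,d\mu)$ or $(T^\perp\Sigma,d\mu\,dy)$. We set $r=\min(\rho,1)$.

\section{Proof of the necessary condition}\label{sec:nec}

Let $S$ be the first term on the right of \eqref{decomp}, let $y=(z-\xi)/(\ell\la)$, and let $\Omega=\lim\la\nabla\gamma$. By the assumptions on the parameters,
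\[
\la\nabla S=\frac{\vartheta_0e^{i\gamma}}{g^{d/4}(\ell\la)^{d/2}}\Big(i\Omega\,Q(y)+\ell^{-1}\nabla Q(y)\Big)+o(1)\quad\text{in }L^2,
\]
where $\Omega$ is tangent and $\nabla Q$ is normal to $\Sigma$. H\"older's inequality gives
$\int|\widetilde u|\,|\la\nabla S|\lesssim\la^{2/(p+1)}\|\widetilde u\|_{L^{p+1}}\to0$. Also $\int|u|\,|\la\nabla\widetilde u|\to0$, by conservation of mass.

For real $\psi\in C_c^\infty(M)$, the function $\mathcal V(t)=\int\psi|u|^2$ is bounded, and
\[
\la\mathcal V'=2\la\im\int\bar u\,\nabla\psi\cdot\nabla u\longrightarrow2\|Q\|^2\int_\Sigma\Omega\cdot\nabla\psi\,d\mu .
\]
Since $1/\la$ is not integrable at $0$, the limit vanishes. By density it vanishes for all $\psi\in C^1(\Sigma)$. Choosing $\psi=\la(t)\gamma(t)$ and letting $t\to0$, we find $\Omega=0$.

Next we use the virial identity
\begin{align*}
\mathcal V''={}&4\int\nabla^2\psi(\nabla u,\nabla\bar u)-\int(\Delta^2\psi+2\nabla\psi\cdot\nabla V)|u|^2\\
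&-\frac{2}{d+2}\int\big(2g\Delta\psi-d\,\nabla\psi\cdot\nabla g\big)|u|^{p+1}.
\end{align*}
Let $\tr_\perp$ denote the trace over the normal space. By \eqref{poho},
\begin{align*}
\la^2\mathcal V''\longrightarrow{}&\|Q\|^2\int_\Sigma\big(2\tr_\perp\nabla^2\psi-2\Delta\psi+d\,\nabla\psi\cdot\nabla\log g\big)\frac{d\mu}{\ell^2}\\
&=-2\|Q\|^2\int_\Sigma\Big(\Delta_\mu\psi-\big(\vec H+\tfrac d2\nabla^\perp\log g\big)\cdot\nabla\psi\Big)\frac{d\mu}{\ell^2},
\end{align*}
where $\Delta_\mu$ is the Laplacian of the weighted manifold $(\Sigma,\mu)$. If this limit were not zero, $\mathcal V''$ would have a fixed sign near $t=0$ and satisfy $|\mathcal V''|\gtrsim t^{-2}$, so $\mathcal V$ would be unbounded. Hence the limit is zero. The restriction of $\psi$ to $\Sigma$ and its normal derivative can be chosen independently. This gives \eqref{minimal}, and $\Delta_\mu(\ell^{-2})=0$ in the sense of distributions. As $\Sigma$ is connected, $\ell$ is constant. \qed

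\section{Introducing a modulation}\label{sec:mod}

From now on the assumptions of Theorem~\ref{main} are in force.

\subsection{Fermi coordinates}
For small $\delta_0$ we identify $\{\rho\le2\delta_0\}$ with a subset of $T^\perp\Sigma$. Let $\nabla_z$ be the gradient in the fibers, and $\nabla_H$ the horizontal gradient defined by the normal connection. In a local orthonormal normal frame, $\nabla_H$ differs from $\nabla_\sigma$ by infinitesimal rotations in $z$. It therefore commutes with every $O(d)$-invariant operator acting in the fibers. Adjoints are taken with respect to $d\mu\,dz$, so that $\nabla_H^*\nabla_H=-\Delta_\mu$ on functions of $\sigma$. For a normal field $X$, $\nabla X$ denotes its normal covariant derivative. Define $J$, $G$ and the symmetric matrix $a$ by
\[
d\vol=J\,d\mu\,dz,\qquad G=gJ^{-2/d},\qquad
|\nabla u|^2=a\,(\nabla_Hu,\nabla_zu)\cdot\overline{(\nabla_Hu,\nabla_zu)} .
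\]

\begin{lemma}\label{geom}
There are $q(\sigma,z)$ and $G_2(\sigma,z)$, homogeneous of degree two in $z$, such that
\begin{equation}\label{aG}
a=\begin{pmatrix}\Id+O(|z|)&O(|z|^2)\\ O(|z|^2)&\Id+q+O(|z|^3)\end{pmatrix},\qquad G=1+G_2+O(|z|^3).
\end{equation}
The Jacobi operator is
\begin{equation}\label{jacobi}
\cJ=\nabla^*\nabla+\tfrac12\nabla_z^2\big(\tr q-d\,G_2\big).
\end{equation}
If $\delta_0$ is small, then for $\rho\le\delta_0$ and $\varphi=\rho^2/2$,
\begin{equation}\label{hess}
|\nabla u|^2-\nabla^2\varphi(\nabla u,\nabla\bar u)\ge\tfrac12|\nabla_Hu|^2-C\rho^2|\nabla u|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Use a parallel frame along the geodesic $\exp_\sigma(sz)$, $0\le s\le1$, and let $S_z$ be the shape operator. By the Jacobi equation, the differential of the normal exponential map sends the horizontal lift of $e\in T_\sigma\Sigma$ to $e-S_ze+O(|z|^2)$, and a vertical vector $\zeta$ to $\zeta+O(|z|^2)$. So $h$ and its inverse $a$ have the block structure in \eqref{aG}, and $J=g(\sigma)^{d/2}(1-\vec H\cdot z+O(|z|^2))$. Hence $G(\sigma,0)=1$, and $\nabla_zG(\sigma,0)=0$ is equivalent to \eqref{minimal}.

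The vertical block of $h$ is $\Id-q+O(|z|^3)$. Therefore the graph of a small normal field $X$ has weighted volume
\[
\int_\Sigma G(X)^{-d/2}\Big(1+\tfrac12\tr q(X)+\tfrac12|\nabla X|^2\Big)d\mu+O(\|X\|_{C^1}^3),
\]
which gives \eqref{jacobi}.

By the Gauss lemma $\nabla\varphi=z\cdot\nabla_z$, and $\nabla^2\varphi$ is half the Lie derivative of $h$ along this field. Its flow preserves the horizontal lifts and dilates the fibers. Thus the horizontal block of $h-\nabla^2\varphi$ is $\Id+O(\rho)$, and the other blocks are $O(\rho^2)$. The horizontal component of $\nabla u$ is $(\Id+O(\rho))\nabla_Hu+O(\rho^2)\nabla_zu$, and \eqref{hess} follows.
\end{proof}

We extend $\varphi$ from $\{\rho\le\delta_0\}$ to a smooth function supported in $\{\rho<2\delta_0\}$, and set
\[
\kappa=\tfrac12\varphi-\tfrac14|\nabla\varphi|^2,\qquad B=\nabla\varphi\cdot\nabla+\tfrac12\Delta\varphi .
\]
Then $\kappa=0$ for $\rho\le\delta_0$, and we can arrange that $\kappa=O(\delta_0^2)$. We fix $\delta_0$ so small that $c^2|\kappa|\le1/4$. A change of $\vartheta_0$ modifies $S_\Sigma$ by $O(t^\infty)$, so we assume that $\vartheta_0$ is supported in $\{\rho<\delta_0\}$ and equals $1$ for $\rho\le\delta_0/2$.

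\subsection{Modulated variables}
The scale $\la$ will serve as the time variable. The modulation consists of a smooth speed $\beta(\la)=c+O(\la^2)$ and a smooth normal field $\xi(\la,\sigma)=O(\la^2)$. Define $\la(t)$, $\gamma(t)$ and $\Theta$ by
\[
\frac{d\la}{dt}=\beta(\la),\quad\la(0)=0,\qquad\frac{d\gamma}{dt}=\frac1{\la^2},\qquad\Theta=\gamma+\frac{\beta\varphi}{2\la}.
\]
With a suitable constant of integration,
\begin{equation}\label{lagamma}
\la=ct+O(t^3),\qquad\gamma=-\frac1{c^2t}+O(t).
\end{equation}
If $u=e^{i\Theta}w(\la,x)$, the left side of \eqref{NLS} equals $\la^{-2}e^{i\Theta}\cN(w)$, where
\[
\cN(w)=i\beta(\la^2\pa_\la+\la B)w+\la^2\Delta w-w+\beta^2\kappa w-\la^2V_\la w+\la^2gf(w),
\]
and $V_\la=V+\beta\beta'\varphi/(2\la)$ is smooth up to $\la=0$.

In the region $\rho\le\delta_0$ we also use the \emph{inner variables}
\begin{equation}\label{inner}
\widehat w(\la,\sigma,y)=\la^{d/2}\big(J^{1/2}w\big)(\la,\sigma,z),\qquad z=\la y+\xi(\la,\sigma).
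\end{equation}
This change preserves the $L^2$ norm. Conjugation by $J^{1/2}$ turns $B$ into $z\cdot\nabla_z+d/2$. It turns $-\Delta+V$ into the divergence form operator with matrix $a$, plus a smooth real potential $V_1(\sigma,z)$. Consequently $\cN$ becomes
\begin{equation}\label{Nhat}
\widehat\cN(v)=i\beta\la^2(\pa_\la-\omega\cdot\nabla_y)v-D^*aDv-v-\la^2\widetilde Vv+Gf(v),
\end{equation}
where
\[
\omega=\pa_\la(\xi/\la),\qquad D=(\la\nabla_H-\nabla\xi\cdot\nabla_y,\ \nabla_y),\qquad\widetilde V=V_1+\frac{\beta\beta'}{4\la}|z|^2 .
\]
All the coefficients are evaluated at $z=\la y+\xi$.

\subsection{Reduced problem}
Let $\Sch$ be the space of smooth functions on $T^\perp\Sigma$ which decay rapidly in the fibers, together with all their derivatives. The following is proved in \S\ref{sec:tune}.

\begin{proposition}\label{approx}
There are $\beta$, $\xi$ as above and $\Phi\in C^\infty([0,1];\Sch)$, with $\Phi=Q+\la^2\Phi_2+O(\la^3)$, such that the function
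\[
W=\vartheta_0(\rho)\,\la^{-d/2}J^{-1/2}\,\Phi\Big(\la,\sigma,\frac{z-\xi}{\la}\Big)
\]
satisfies $\|\cN(W)\|_{H^k(M)}=O(\la^\infty)$ for every $k$.
\end{proposition}

Let $\ureg$ be the local $H^\infty$ solution of \eqref{NLS} with $\ureg(0)=u^*$. By the equation, each $\pa_t^j\ureg(0)$ vanishes to infinite order on $\Sigma$. So every space-time derivative of $\ureg$ is $O((t+r)^k)$ for all $k$. Since $\Phi$ decays rapidly, any product of a derivative of $\ureg$ with a derivative of $e^{i\Theta}W$ is $O(t^\infty)$. Thus
\begin{equation}\label{U}
U=e^{i\Theta}W+\ureg\quad\text{satisfies}\quad R:=i\pa_tU+\Delta U-VU+gf(U)=O(t^\infty)
\end{equation}
in every $H^k(M)$.

\begin{theorem}\label{reduced}
For every large $N$ there are $T>0$ and a solution $u\in C((0,T];H^m)$ of \eqref{NLS} such that $\|u(t)-U(t)\|_{H^m}\le t^N$.
\end{theorem}

\begin{proof}[Theorem~\ref{reduced} implies Theorem~\ref{main}]
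We have \eqref{lagamma}, $\xi=O(t^2)$ and $J^{-1/2}=g(\sigma)^{-d/4}+O(|z|)$. So, as a function of $(\sigma,z/(ct))$, the difference $t^{d/2}(e^{i\Theta}W-S_\Sigma)$ is $O(t)$ in $\Sch$. Moreover $\ureg(t)-u^*=O(t)$ in $H^m\subset L^\infty$. This gives \eqref{asympt}. The last assertion holds because $e^{i\Theta}W=O(t^\infty)$ away from $\Sigma$.
\end{proof}

\section{The linearized operator}\label{sec:lin}

For $v=v_1+iv_2$ on $\R^d$, with $v_1,v_2$ real, let $Lv=L_+v_1+iL_-v_2$, where
\[
L_+=-\Delta+1-pQ^{p-1},\qquad L_-=-\Delta+1-Q^{p-1}.
\]
We use the following known facts \cite{We85,Kw89,CGNT07}. Both operators have essential spectrum $[1,\infty)$. The operator $L_-$ is nonnegative, with kernel $\R Q$. The kernel of $L_+$ is spanned by the $\pa_jQ$. The operator $L_+$ has exactly one negative eigenvalue $-\nu$, which is simple, with a positive radial eigenfunction $\chi\in\Sch(\R^d)$. We normalize $\|\chi\|=1$. On the orthogonal complement of its kernel, $L$ has an inverse which is continuous on the Schwartz class. With $\Lambda=\frac d2+y\cdot\nabla$,
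\begin{equation}\label{alg}
\begin{gathered}
L_+\Lambda Q=-2Q,\qquad L_-(yQ)=-2\nabla Q,\qquad L_+Q=-(p-1)Q^p,\\
(\Lambda Q,Q)=0,\qquad(\Lambda Q,|y|^2Q)=-\|yQ\|^2 .
\end{gathered}
\end{equation}
Set $\alpha=(\chi,Q)>0$. The first identity gives $(\chi,\Lambda Q)=2\alpha/\nu$.

Let $\Pi$ be the orthogonal projection onto the $O(d)$-invariant space
\[
Z=\operatorname{span}_\R\{\chi,\ \Lambda Q,\ \pa_1Q,\dots,\pa_dQ,\ iQ\},
\]
and write $v^\flat=v-\Pi v=v_1^\flat+iv_2^\flat$. In the next lemma, $x$ stands for the square of the rescaled tangential frequency. The unstable range is $0<x<\nu$.

\begin{lemma}\label{coer}
There are $c_0\in(0,\frac14]$ and $C_0$ with the following property. Let $0<\eta<1$, and let $\psi:[0,\infty)\to[0,1]$ equal $1$ on $[0,\nu]$ and $0$ on $[\nu+\eta,\infty)$. Then for all $x\ge0$ and $v\in H^1(\R^d)$,
\begin{multline*}
(Lv,v)+x\|v\|^2+\frac{2\psi(x)}\alpha\Big[(\nu-x)(v_1,Q)(v_1,\chi)+x\,(v_2,Q)(v_2,\chi)\Big]\\
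\ge c_0\Big(\|v^\flat\|_{H^1}^2+x\|v^\flat\|^2+x\|v_2\|^2\Big)-C_0\eta\,x\|v\|^2 .
\end{multline*}
\end{lemma}

\begin{proof}
\emph{Real part.} Let $\mathfrak q_x(v_1)$ be the part of the left side that involves $v_1$. We have
\[
\mathfrak q_0(v_1)=(L_+v_1,v_1)+\frac{2\nu}\alpha(v_1,Q)(v_1,\chi),\qquad
\mathfrak q_\nu(v_1)=((L_++\nu)v_1,v_1).
\]
The kernel of $\mathfrak q_0$ contains the $\pa_jQ$. It also contains $\Lambda Q$, because
\[
\mathfrak q_0(\Lambda Q,v_1)=-2(Q,v_1)+\frac\nu\alpha(\Lambda Q,\chi)(v_1,Q)=0 .
\]
Subtract from $v_1$ a combination of these functions, so as to obtain a function $v'$ orthogonal to $\chi$ and to the $\pa_jQ$. Then
\[
\mathfrak q_0(v_1)=(L_+v',v')\gtrsim\|v'\|_{H^1}^2\gtrsim\|v_1^\flat\|_{H^1}^2 .
\]
Likewise $\mathfrak q_\nu(v_1)\gtrsim\|v_1-(v_1,\chi)\chi\|_{H^1}^2\gtrsim\|v_1^\flat\|_{H^1}^2$. For $0\le x\le\nu$, the form $\mathfrak q_x$ is a convex combination of $\mathfrak q_0$ and $\mathfrak q_\nu$. For $x\ge\nu$, we have
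$\mathfrak q_x(v_1)\ge\mathfrak q_\nu(v_1)+(x-\nu)\|v_1\|^2-C\eta\|v_1\|^2$.
The required bound follows in both cases.

\emph{Imaginary part.} We first check that $\nu\le8$. If $d=1$, then $L_+=-\pa_y^2+1-15\cosh^{-2}(2y)$, so $\chi$ is a multiple of $\cosh^{-3/2}(2y)$ and $\nu=8$. If $d=2$, the sharp Gagliardo--Nirenberg inequality \cite{We83} gives $\|\chi\|_{L^4}^4\le2\|\nabla\chi\|^2/\|Q\|^2$. With \eqref{poho} this yields $\int Q^2\chi^2\le2\|\nabla\chi\|$, whence $-\nu\ge\|\nabla\chi\|^2+1-6\|\nabla\chi\|\ge-8$.

Now $-\nu\alpha^2\le(L_+Q,Q)=-(2+4/d)\|Q\|^2$, so $\|Q\|\le\sqrt2\,\alpha$. The lowest eigenvalue of the form $2(v_2,Q)(v_2,\chi)$ is $\alpha-\|Q\|$. Therefore
\[
\frac2\alpha(v_2,Q)(v_2,\chi)\ge(1-\sqrt2)\|v_2\|^2\ge-\frac12\|v_2\|^2 .
\]
Since $(L_-v_2,v_2)\gtrsim\|v_2^\flat\|_{H^1}^2$, the lemma follows.
\end{proof}

\section{Tuning the modulation}\label{sec:tune}

We prove Proposition~\ref{approx}. Call a triple of formal series \emph{admissible} if
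\[
\beta=c+\sum_{l\ge1}\beta_{2l}\la^{2l},\qquad\xi=\sum_{l\ge1}\xi_{2l}\la^{2l},\qquad\Phi=Q+\sum_{j\ge2}\Phi_j\la^j,
\]
where $\Phi_j\in\Sch$ has the parity $\Phi_j(\sigma,-y)=(-1)^j\overline{\Phi_j(\sigma,y)}$. Replace the coefficients of \eqref{Nhat} by their Taylor series. By \eqref{aG},
\[
\widehat\cN(\Phi)=\sum_{j\ge2}R_j\la^j,\qquad R_j\in\Sch .
\]
The operator $\widehat\cN$ commutes with $v(\la,\sigma,y)\mapsto\overline{v(-\la,\sigma,-y)}$, so $R_j$ has the same parity as $\Phi_j$.

Adding $\la^j\zeta$ to $\Phi$ leaves $R_2,\dots,R_{j-1}$ unchanged. It adds $-L\zeta$ to $R_j$, and $icj\zeta$ to $R_{j+1}$. Hence $R_j$ can be removed, within the admissible class, provided that in every fiber
\begin{equation}\label{solv}
(R_j,iQ)=0,\qquad(R_j,\nabla Q)=0 .
\end{equation}
For even $j$, both conditions follow from parity.

\subsection{The second order}
Start from $(\beta,\xi,\Phi)=(c,0,Q)$. Then $R_2$ is real. We remove it by taking $\Phi_2$ real and even in $y$, with
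\begin{equation}\label{Phi2}
L_+\re\Phi_2=\dv_y\big(q(\sigma,y)\nabla Q\big)-V_1(\sigma,0)Q+G_2(\sigma,y)Q^p .
\end{equation}
The right side is minus the gradient at $Q$ of the functional
\[
\int\Big(\tfrac12\,q\nabla v\cdot\nabla v+\tfrac12V_1(\sigma,0)v^2-\tfrac1{p+1}G_2\,v^{p+1}\Big)dy .
\]
As $q$ and $G_2$ are quadratic, this functional is invariant under the dilations that preserve the $L^2$ norm. So the right side of \eqref{Phi2} is orthogonal to $\Lambda Q$, and \eqref{alg} gives
\begin{equation}\label{cancel}
(\Phi_2,Q)=0\quad\text{on }\Sigma .
\end{equation}
For the term containing $G_2$, this is the cancellation found in \cite{RS11}. The later steps do not change $\re\Phi_2$, so \eqref{Phi2} and \eqref{cancel} remain valid.

\subsection{The odd orders}
Let $j\ge3$ be odd, and suppose that $R_2=\dots=R_{j-1}=0$. We obtain \eqref{solv} by three admissible modifications, each of which keeps these coefficients zero. For $j=3$ only the third one is used. Indeed, $R_3$ is then the sum of $2ic\Phi_2$ and a real function, so $(R_3,iQ)=0$ by \eqref{cancel}.

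\subsubsection*{The speed}
Let $j\ge5$ and $k=j-3$. Add $b\la^k$ to $\beta$, with $b\in\R$. This changes $R_{j-1}$ by
\[
-b\Big(\frac{ck}4|y|^2Q+i\xi_2\cdot\nabla Q\Big),
\]
and it changes $R_j$ by the sum of $2ib\Phi_2$ and a real function. Write the displayed function as $L\zeta$, with $\zeta$ orthogonal to the kernel, and add $\la^{j-1}\zeta$ to $\Phi$. By \eqref{alg},
\[
(\zeta,Q)=-\tfrac12(L\zeta,\Lambda Q)=-\tfrac18bck\|yQ\|^2 .
\]
In view of \eqref{cancel}, the total change of $(R_j,iQ)$ is the constant $-\frac18bc^2k(j-1)\|yQ\|^2$. We choose $b$ so that $(R_j,iQ)$ has mean zero on $(\Sigma,\mu)$.

\subsubsection*{The phase}
Let $j\ge5$ and $k=j-2$. Multiply $\Phi$ by $e^{i\la^k\theta}$, with $\theta\in C^\infty(\Sigma;\R)$. This changes $\widehat\cN(\Phi)$ by
\[
-ck\la^{j-1}\theta Q+i\la^j(\Delta_\mu\theta)Q+O(\la^{j+1}).
\]
The first term is removed by adding $\frac12ck\la^{j-1}\theta\Lambda Q$ to $\Phi$. This adds to $R_j$ a multiple of $i\Lambda Q$, which is orthogonal to $iQ$. So $(R_j,iQ)$ changes by $\|Q\|^2\Delta_\mu\theta$. Since it had mean zero and $\Sigma$ is connected, we can make it vanish.

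\subsubsection*{The position}
Let $j\ge3$ and $k=j-1$. For a smooth normal field $X$, add $\la^kX$ to $\xi$, and add $\frac i2c(k-1)\la^kX\cdot yQ$ to $\Phi$. At order $\la^k$, the change of $\omega$ contributes $-ic(k-1)X\cdot\nabla Q$. By \eqref{alg}, the change of $\Phi$ contributes the opposite. By \eqref{aG}, $R_j$ changes by the real function
\[
-\frac{c^2k(k-1)}2X\cdot yQ+(\nabla^*\nabla X)\cdot\nabla Q+\dv_y\big((X\cdot\nabla_yq)\nabla Q\big)+(X\cdot\nabla_yG_2)Q^p .
\]
The four terms come from $\pa_\la\Phi$, from the horizontal block of $a$, from its vertical block, and from $G$. The quantity $(R_j,iQ)$ is unaffected. Take the scalar product with $\nabla Q$ and integrate by parts. By \eqref{poho} and \eqref{jacobi}, $(R_j,\nabla Q)$ changes by
\[
\frac{\|Q\|^2}2\Big(\frac{c^2k(k-1)}2+\cJ\Big)X .
\]
As $k$ is even, this elliptic operator is invertible by \eqref{nonres}. So we can make $(R_j,\nabla Q)$ vanish.

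\subsection{Conclusion}
Step $j$ modifies only coefficients of order at least $j-3$. The induction therefore produces an admissible triple with $\widehat\cN(\Phi)=0$ as a formal series. By Borel's lemma, there are smooth $\beta$, $\xi$ and $\Phi$ with these Taylor series at $\la=0$. In the region $\rho\le\delta_0$, the Taylor remainders of the coefficients of \eqref{Nhat} grow polynomially in $y$, whereas $\Phi$ decays rapidly. The cutoff $\vartheta_0$ acts only where $|y|\gtrsim1/\la$. Hence $\cN(W)=O(\la^\infty)$ in every $H^k$. \qed

\section{A Carleman estimate}\label{sec:carl}

The linearization of \eqref{NLS} at $U$ is the real-linear operator
\[
\cP=i\pa_t+\Delta-V+gf'(U),
\]
where $f'(U)$ is the real differential of $f$, a symmetric $2\times2$ matrix.

\begin{proposition}\label{carleman}
For every large $N$ there are $T_N>0$ and $C_N$ such that
\[
\|t^{N+3}\eps\|_{L^2_tL^2_x}\le C_N\|t^N\cP\eps\|_{L^2_tH^1_x}\qquad\text{for all }\eps\in C_c^\infty((0,T_N)\times M).
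\]
\end{proposition}

\subsection{The operator in modulated variables}
Let $Y$ be a vector field with fixed compact support, smooth up to $\la=0$, which equals $\omega\cdot\nabla_z$ for $\rho\le\delta_0$. Put $B_1=Y\cdot\nabla+\frac12\dv Y$. If $\eps=e^{i\Theta}w$, then $\la^2e^{-i\Theta}\cP\eps=Pw$, where
\begin{align*}
P&=i\beta\cD-\cL,\qquad\qquad\cD=\la^2\pa_\la+\la B+\la^3B_1,\\
\cL&=-\la^2\Delta+1-\beta^2\kappa+\la^2V_\la+i\beta\la^3B_1-\la^2gf'(W)-\cZ,\\
\cZ&=\la^2g\big(f'(W+e^{-i\Theta}\ureg)-f'(W)\big).
\end{align*}
The operators $B$ and $B_1$ are skew-symmetric, and $\cL$ is symmetric. We have added and subtracted $B_1$ so that $\cD$ becomes $\la^2\pa_\la$ in the inner variables.

For a multiplication operator $\Psi$ we have $[\cD,\Psi]=\la\cX\Psi$, where $\cX=\la\pa_\la+(\nabla\varphi+\la^2Y)\cdot\nabla$. Since $\cX\Theta=O(1/\la)$, the flatness of $\ureg$ gives
\begin{equation}\label{Zbound}
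|\cZ|+\la|\cX\cZ|\le C_k\la^2(\la+r)^k\qquad\text{for all }k .
\end{equation}
Set $K=\la\nabla_H$ and $A=K^*K$ in the inner variables, and
\[
\|w\|_1^2=\|w\|^2+\la^2\|\nabla w\|^2\ \text{ on }M,\qquad
\|v\|_1^2=\|v\|^2+\|\nabla_yv\|^2+\|Kv\|^2\ \text{ on }T^\perp\Sigma .
\]
Gauge invariance gives $P(iW)=i\cN(W)+\cZ(iW)$. Also $\cL(iW)=-\beta\cD W-P(iW)$, and $\pa_\la\Phi=O(\la)$. Hence
\begin{equation}\label{gauge}
\|P(iW)\|_1=O(\la^\infty),\qquad\|\cL(iW)\|=O(\la^3).
\end{equation}

\begin{lemma}\label{comm}
For small $\la$,
\[
\frac1\la\ip{[\cD,\cL]w,w}\ge\la^2\int_{\rho\le\delta_0}|\nabla_Hw|^2-C\int_M(\la+r)^2\big(|w|^2+\la^2|\nabla w|^2\big).
\]
\end{lemma}

\begin{proof}
After integration by parts, the term $-\la^2\Delta$ of $\cL$ contributes
\[
2\la^2\int\big(|\nabla w|^2-\nabla^2\varphi(\nabla w,\nabla\bar w)\big)+O(\la^2\|w\|_1^2),
\]
to which we apply \eqref{hess}. The terms $\la^2V_\la$ and $i\beta\la^3B_1$ contribute $O(\la^2\|w\|_1^2)$. The function $\cX(\beta^2\kappa)$ is bounded and vanishes for $\rho\le\delta_0$. In the inner variables, $\cX=\la\pa_\la$ and $\la^2gf'(W)=Gf'(\vartheta_0\Phi)$. There $\la\pa_\la G=O(\la^2\ip y^2)$ by \eqref{aG}, and $\la\pa_\la\Phi=O(\la^2)$ in $\Sch$. So $\cX(\la^2gf'(W))=O(\la^2)$. Finally, $\cZ$ is handled by \eqref{Zbound}.
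\end{proof}

We now compare $\cL$ with the model operator $L+A$. In the inner variables, for $\rho\le\delta_0/2$, the bilinear form of $\cL-L-A$ has the density
\begin{multline}\label{density}
\re\Big\{aDv\cdot\overline{D\tv}-\nabla_yv\cdot\overline{\nabla_y\tv}-Kv\cdot\overline{K\tv}\\
+\Big(\la^2\widetilde Vv+i\beta\la^2\omega\cdot\nabla_yv-\big(Gf'(\Phi)-f'(Q)+\cZ\big)v\Big)\overline{\tv}\Big\}.
\end{multline}
For $0<\delta\le\delta_0/4$, let $\cR(v,\tv)$ be the integral of \eqref{density} over $\{\rho\le2\delta\}$. We call a function on $T^\perp\Sigma$ \emph{localized} if its restriction to each fiber belongs to the finite-dimensional space $Z+iZ$.

\begin{lemma}\label{pert}
For small $\la\le\delta$, the following hold.
\begin{enumerate}
\item[(i)] $|\cR(v,v)|\le C_1\delta\|v\|_1^2$, with $C_1$ independent of $\delta$.
\item[(ii)] If $v$ or $\tv$ is localized, then $|\cR(v,\tv)|\lesssim\la\|Kv\|\|K\tv\|+\la^2\|v\|_1\|\tv\|_1$.
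\item[(iii)] If $v$ and $\tv$ belong to $\R\,iQ$ in each fiber, then
\[
|\cR(v,\tv)|\lesssim\la\big(\|Kv\|+\la\|v\|\big)\big(\|K\tv\|+\la\|\tv\|\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $[v]=|v|+|\nabla_yv|+|Kv|$. By \eqref{aG}, \eqref{Zbound}, $\xi=O(\la^2)$ and $\Phi-Q=O(\la^2)$, the density is bounded by
\[
C\la\ip y|Kv||K\tv|+C\la^2\ip y^2[v][\tv].
\]
On the domain of integration $\la\ip y\lesssim\delta$, which gives (i). The space $Z+iZ$ is rotation invariant, so $K$ preserves localized functions. They absorb the weights $\ip y$, and (ii) follows.

For (iii), write $v=i\theta Q$ and $\tv=i\widetilde\theta Q$. The terms containing $K\theta$ or $K\widetilde\theta$ are acceptable by the bound above. The others are $\theta\widetilde\theta$ times the density at $(iQ,iQ)$. The integral of the latter over a fiber is
\[
\la^2\int\Big(q\nabla Q\cdot\nabla Q+V_1(\sigma,0)Q^2-G_2Q^{p+1}-(p-1)Q^p\re\Phi_2\Big)dy+O(\la^3).
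\]
This integral vanishes, as one sees by pairing \eqref{Phi2} with $Q$ and using $L_+Q=-(p-1)Q^p$.
\end{proof}

We fix $\delta$ so that $C_1\delta\le c_0/4$. We also fix smooth functions $\vartheta$, $\vartheta_{\rm out}$ of $\rho$ with $\vartheta^2+\vartheta_{\rm out}^2=1$, such that $\vartheta=1$ for $\rho\le\delta$ and $\vartheta$ is supported in $\{\rho<2\delta\}$.

\subsection{Decomposition of a test function}
Let $w\in C_c^\infty((0,\la_0)\times M)$ and $F=Pw$. In the rest of this section, constants do not depend on $w$, on the small number $\la_0$, or on the parameters $N\ge4$ and $\eta\in(0,1)$, unless a subscript says so. We write
\[
\pa_s=\beta\la^2\pa_\la,\qquad\av{b}=\int_0^{\la_0}b(\la)\,\la^{2N-1}d\la .
\]
For compactly supported $b$, integration by parts gives
\begin{equation}\label{ibp}
\av{\la\pa_\la b}=-2N\av b,\qquad\big|\av{\pa_sb}\big|\lesssim N\av{\la|b|}.
\end{equation}
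It also gives Hardy's inequality, for $b$ with values in a Hilbert space:
\begin{equation}\label{hardy}
\av{\la^k\|b\|^2}\lesssim N^{-2}\av{\la^{k-2}\|\pa_sb\|^2},\qquad|k|\le4 .
\end{equation}

We first remove the constant phase. Define the real function $\tau(\la)$ by
\begin{equation}\label{orth}
\tw=w-i\tau W,\qquad v=v_1+iv_2=\widehat{\vartheta\tw},\qquad\ip{v,iQ}=0 .
\end{equation}
This is possible, with $|\tau|\lesssim\|w\|$, because $\widehat{\vartheta W}=Q+O(\la^2)$ in $L^2$. Then
\begin{equation}\label{Ptw}
P\tw=\widetilde F+(\pa_s\tau)W,\qquad\widetilde F=F-\tau P(iW).
\end{equation}
With $\Pi$ acting in each fiber, set
\begin{gather*}
E=\|v^\flat\|_1^2+\|Kv_2\|^2+\|\vartheta_{\rm out}\tw\|_1^2,\qquad I=\la^2\|v_1\|^2,\qquad\cE=E+I+\|Kv\|^2,\\
\cF=\la^{-2}\|\widetilde F\|_1+\la^{-1}|\ip{w,W}|,\qquad\Err=\la\cE+\la^{-1}\cF^2 .
\end{gather*}
Our goal is $\av\cE\le C_N\av\Err$. Note that $\cE^{1/2}\cF\le\Err$.

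By \eqref{orth} and the Poincar\'e inequality on $\Sigma$, we have $\la\|v_2\|\lesssim E^{1/2}$. Splitting $v=v^\flat+\Pi v$, we deduce
\begin{equation}\label{sizes}
\la^2\|\tw\|^2\lesssim E+I,\qquad\int_M(\la+r)^2\big(|\tw|^2+\la^2|\nabla\tw|^2\big)\lesssim E+I+\la^2\cE .
\end{equation}
In particular $\la\|v\|_1\lesssim\la\|\tw\|_1\lesssim\cE^{1/2}$. Since $\ip{w,W}=\ip{\tw,W}=\ip{v,Q}+O(\la^2\|\tw\|)$, we also have
\begin{equation}\label{massmode}
\la^{-1}|\ip{v,Q}|\lesssim(E+I)^{1/2}+\cF .
\end{equation}

For localized $\tv$, define $\Rem(\tv)$ by
\begin{equation}\label{modeeq}
\ip{i\pa_sv,\tv}=\ip{(L+A)v+(\pa_s\tau)Q,\tv}+\Rem(\tv).
\end{equation}

\begin{lemma}\label{rem}
We have
\begin{align}
\la|\pa_s\tau|&\lesssim I^{1/2}+\la^2(\cE^{1/2}+\cF),\label{tau}\\
|\Rem(\tv)|&\lesssim\la(\cE^{1/2}+\cF)\|\tv\|_1 .\label{rem1}
\end{align}
If moreover $\tv=\Pi\tv$, $\|\tv_1\|\lesssim\|v_1\|$, $\|\tv_2\|\lesssim\|v_2\|$ and $\|K\tv\|\lesssim\|Kv\|$, then
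\begin{equation}\label{rem2}
|\cR(v,\tv)|+|\Rem(\tv)|\lesssim I^{1/2}(E+I)^{1/2}+\Err .
\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{Ptw} by $\vartheta$ and pass to the inner variables. The commutator $[P,\vartheta]\tw$ is supported where $|y|\gtrsim1/\la$, and $\tv$ decays rapidly. Hence
\begin{equation}\label{rem0}
|\Rem(\tv)-\cR(v,\tv)|\lesssim\big(\la^2|\pa_s\tau|+\|\widetilde F\|+\la^4\|\tw\|_1\big)\|\tv\| .
\end{equation}
Take $\tv=Q$ in \eqref{modeeq}. The left side vanishes by \eqref{orth}, and $KQ=0$. With Lemma~\ref{pert}(ii) we get $|\pa_s\tau|\lesssim\|v_1\|+\la^2\|\tw\|_1+\|\widetilde F\|$, which gives \eqref{tau}. The right side of \eqref{rem0} is therefore at most
\[
C\big(I^{1/2}+\la\cE^{1/2}+\la\cF\big)\,\la\|\tv\| .
\]
Together with Lemma~\ref{pert}(ii), this proves \eqref{rem1}. By \eqref{sizes}, it also reduces \eqref{rem2} to the bound on $\cR(v,\tv)$.

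Write $v=v^\flat+\Pi v_1+\Pi(iv_2)$. By Lemma~\ref{pert}(ii), $|\cR(v^\flat,\tv)|\lesssim\la\cE$ and
\[
|\cR(\Pi v_1,\tv)|+|\cR(\Pi(iv_2),\tv_1)|\lesssim\la^2\|v_1\|\|v\|+\la\cE\lesssim I^{1/2}(E+I)^{1/2}+\la\cE .
\]
By Lemma~\ref{pert}(iii), $|\cR(\Pi(iv_2),i\tv_2)|\lesssim\la\cE$.
\end{proof}

\subsection{Energy estimates}
Let $\cH=\ip{\cL\tw,\tw}$.

\begin{lemma}\label{energy}
There is $c_1>0$ such that
\begin{align}
2N\av\cH+c_1\av{\|Kv\|^2}&\le C\av{E+I+\Err},\label{upper}\\
\av I&\le CN^{-2}\av\cE+C\av\Err .\label{Ibound}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{Ptw},
\[
\la\pa_\la\cH=\frac1\la\ip{[\cD,\cL]\tw,\tw}-\frac2{\beta\la}\ip{\cL\tw,i\widetilde F}-\frac{2\pa_s\tau}{\beta\la}\ip{\tw,\cL(iW)} .
\]
The second term is $O(\cE^{1/2}\cF)$. The third is $O(E+I+\Err)$, by \eqref{gauge}, \eqref{sizes} and \eqref{tau}. From \eqref{inner} we have
\[
\|Kv\|^2\lesssim\la^2\int_{\rho\le\delta_0}|\nabla_H\tw|^2+\la^2\|\tw\|_1^2 .
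\]
So Lemma~\ref{comm} and \eqref{sizes} give $\la\pa_\la\cH\ge c_1\|Kv\|^2-C(E+I+\Err)$. Now \eqref{upper} follows from \eqref{ibp}.

On the range of $\Pi$, the operator $\la^{-2}A$ is the connection Laplacian of a bundle of finite rank over $\Sigma$. Let $b=(1+A)^{-1/2}\Pi v_1$. For real $\tv=\Pi\tv$, equation \eqref{modeeq} tested against $i\tv$ reads
\[
\ip{\pa_sv_1,\tv}=\ip{v_2^\flat,L_-\tv}+\ip{Kv_2,K\tv}+\Rem(i\tv).
\]
By \eqref{rem1}, this is bounded by $C(\cE^{1/2}+\cF)\|(1+A)^{1/2}\tv\|$. The operator $\pa_s(1+A)^{-1/2}$ has norm $O(\la)$. Thus $\|\pa_sb\|\lesssim\cE^{1/2}+\cF$. Since $I\lesssim\la^2\|b\|^2+\la^2\cE$, inequality \eqref{hardy} with $k=2$ gives \eqref{Ibound}.
\end{proof}

\subsection{A lower bound for the averaged energy}

\begin{lemma}\label{lower}
For every $\eta\in(0,1)$,
\[
\av\cH\ge\frac{c_0}2\av E-C\av I-CN\eta^{1/2}\av\cE-C_{N,\eta}\av\Err .
\]
\end{lemma}

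\begin{proof}
Take a smooth $\psi$ as in Lemma~\ref{coer}. On functions of $\sigma$ we have $A=-\la^2\Delta_\mu$. Define three functions on $\Sigma$, and a corrector, by
\[
b_1=(v_1,Q),\qquad b_2=(v_2,\chi),\qquad b_3=(v_2,\Lambda Q),\qquad\cM=\frac2\alpha\ip{\psi(A)b_1,b_2}.
\]

\emph{Step 1: a lower bound for $\cH+\pa_s\cM$.}
Since $\vartheta^2+\vartheta_{\rm out}^2=1$,
\[
\cH=\ip{\cL\vartheta\tw,\vartheta\tw}+\ip{\cL\vartheta_{\rm out}\tw,\vartheta_{\rm out}\tw}-\la^2\int\big(|\nabla\vartheta|^2+|\nabla\vartheta_{\rm out}|^2\big)|\tw|^2 .
\]
The last term is $O(\la^2\cE)$ by \eqref{sizes}. For small $\la$ the second term is at least $\frac14\|\vartheta_{\rm out}\tw\|_1^2$, because $c^2|\kappa|\le\frac14$. The first term equals
\[
\ip{(L+A)v,v}+\cR(v^\flat,v^\flat)+\cR(\Pi v,v^\flat)+\cR(v,\Pi v).
\]
We bound the three remainders by Lemma~\ref{pert}(i), Lemma~\ref{pert}(ii) and \eqref{rem2}, respectively. This gives
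\begin{equation}\label{H0}
\cH\ge\ip{(L+A)v,v}+\tfrac14\|\vartheta_{\rm out}\tw\|_1^2-\tfrac{c_0}4E-CI^{1/2}(E+I)^{1/2}-C\,\Err .
\end{equation}

Next, test \eqref{modeeq} against $iQ\,\psi(A)b_2$ and against $\chi\,\psi(A)b_1$. Since $L_-Q=0$ and $L_+\chi=-\nu\chi$, we find
\begin{align*}
\pa_s\cM={}&\cM'-2(\pa_s\tau)\ip{v,Q}+\frac{4\beta\la}\alpha\ip{A\psi'(A)b_1,b_2}\\
&+\frac2\alpha\Rem\big(iQ\,\psi(A)b_2-\chi\,\psi(A)b_1\big),
\end{align*}
where
\[
\cM'=\frac2\alpha\Big[\big\langle\psi(A)(\nu-A)(v_1,Q),(v_1,\chi)\big\rangle+\big\langle\psi(A)A(v_2,Q),(v_2,\chi)\big\rangle\Big].
\]
The term containing $\psi'$ is at most $C_\eta\la\|Kv\|^2$. For the others we use \eqref{massmode}, \eqref{tau} and \eqref{rem2}, noting that $\psi(A)$ has norm at most $1$. Thus
\begin{equation}\label{M0}
|\pa_s\cM-\cM'|\le CI^{1/2}(E+I)^{1/2}+C_\eta\Err .
\end{equation}

We claim that
\begin{equation}\label{model}
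\ip{(L+A)v,v}+\cM'\ge c_0\big(\|v^\flat\|_1^2+\|Kv_2\|^2\big)-C_0\eta\|Kv\|^2 .
\end{equation}
Averaging over $O(d)$ in the fibers commutes with $L$, $K$ and $\Pi$. So we may treat separately the part of $v$ that is radial in $y$ and the part orthogonal to it. Expand the radial part in eigenfunctions of $-\Delta_\mu$, and apply Lemma~\ref{coer} to each coefficient, with $x$ equal to the corresponding eigenvalue of $A$. The other part does not contribute to $\cM'$. For it we use Lemma~\ref{coer} with $x=0$ in each fiber, together with $\|Kv^\flat\|^2+\|Kv_2\|^2\le2\|Kv\|^2$. This proves \eqref{model}.

Combining \eqref{H0}, \eqref{M0}, \eqref{model} and Young's inequality, we obtain
\begin{equation}\label{pointwise}
\cH+\pa_s\cM\ge\frac{c_0}2E-C_0\eta\cE-CI-C_\eta\Err .
\end{equation}

\emph{Step 2: the low frequencies of $b_1$.}
Fix a smooth function $\psi_0:[0,\infty)\to[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and let $\pi=\psi_0(A/\eta^2)$. Test \eqref{modeeq} against $iQ\,\pi^2b_3$ and against $\Lambda Q\,\pi^2b_1$. By \eqref{alg},
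\begin{align*}
\pa_s\ip{\pi b_1,\pi b_3}={}&2\|\pi b_1\|^2-\ip{\pi b_1,\pi A(v_1,\Lambda Q)}+\ip{\pi A(v_2,Q),\pi b_3}\\
&+2\ip{\pi b_1,(\pa_s\pi)b_3}+\Rem\big(iQ\,\pi^2b_3-\Lambda Q\,\pi^2b_1\big).
\end{align*}
The operator $\pi A^{1/2}$ has norm at most $\eta$, and $\pa_s\pi$ has norm $O(\la)$. Moreover $\|b_3\|\lesssim\|v^\flat\|\le\cE^{1/2}$, since $(\Lambda Q,Q)=0$. With \eqref{rem1} we get
\begin{align*}
\pa_s\ip{\pi b_1,\pi b_3}&\ge2\|\pi b_1\|^2-C\big((\eta+\la)\cE^{1/2}+\la\cF\big)\big(\|\pi b_1\|+\cE^{1/2}\big)\\
&\ge\|\pi b_1\|^2-C\eta\cE-C\,\Err .
\end{align*}
By \eqref{ibp}, the average of the left side is at most $\frac12\av{\|\pi b_1\|^2}+CN^2\av{\la^2\cE}$. Hence
\begin{equation}\label{lowfreq}
\av{\|\pi b_1\|^2}\le C\eta\av\cE+C_N\av\Err .
\end{equation}

\emph{Step 3: the corrector is small on average.}
Write $b_1=\pi b_1+(1-\pi)b_1$. We have $\la\|b_2\|\lesssim\cE^{1/2}$, and $A\ge\eta^2/2$ on the range of $1-\pi$. Therefore
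\[
\la|\cM|\lesssim\|\pi b_1\|\,\cE^{1/2}+\la\eta^{-2}\|Kv\|^2\lesssim\eta^{-1/2}\|\pi b_1\|^2+\eta^{1/2}\cE+\eta^{-2}\Err .
\]
By \eqref{ibp} and \eqref{lowfreq}, $|\av{\pa_s\cM}|\le CN\eta^{1/2}\av\cE+C_{N,\eta}\av\Err$. Averaging \eqref{pointwise} finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{carleman}}
Insert Lemma~\ref{lower} into \eqref{upper}, and then use \eqref{Ibound}. This gives
\[
(c_0N-C)\av E+c_1\av{\|Kv\|^2}+\av I\le C\big(N^{-1}+N^2\eta^{1/2}\big)\av\cE+C_{N,\eta}\av\Err .
\]
Take $N$ large, then $\eta$ small, then $\la_0$ small. All the terms containing $\cE$ on the right are absorbed, so
\begin{equation}\label{Ebound}
\av\cE\le C_N\av{\la^{-1}\cF^2}.
\end{equation}

It remains to return to $w$ and $F$. The symmetry of $\cL$ gives
\[
\pa_s\ip{w,W}=\ip{F,iW}-\ip{w,P(iW)}.
\]
By \eqref{gauge}, \eqref{Ptw} and \eqref{hardy} with $k=-3$,
\[
\av{\la^{-1}\cF^2}\lesssim\av{\la^{-5}\|F\|_1^2+\la^5\|w\|^2}.
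\]
By \eqref{sizes}, \eqref{tau} and \eqref{hardy} with $k=4$,
\[
\av{\la^4\|w\|^2}\lesssim\av{\la^4\|\tw\|^2+\la^4\tau^2}\lesssim\av{\cE+\cF^2}.
\]
Combine these two bounds with \eqref{Ebound}, and decrease $\la_0$. We obtain
\[
\av{\la^4\|w\|^2}\le C_N\av{\la^{-5}\|Pw\|_1^2}.
\]
For $\eps=e^{i\Theta}w$ we have $\|Pw\|_1\lesssim\la^2\|\cP\eps\|_{H^1}$, because $\la\nabla\Theta$ is bounded. Since $\la\sim ct$, it follows that
\[
\int t^{2N+3}\|\eps\|^2dt\le C_N\int t^{2N-2}\|\cP\eps\|_{H^1}^2dt .
\]
Replacing $N$ by $N+1$ yields the proposition. \qed

\section{Fixed point argument}\label{sec:fix}

For $k\in\mathbf Z$, let $\mathbf Y^k_N$ be the space with norm $\|t^{-N}\eps\|_{L^2((0,T);H^k)}$. Let $\mathbf X_N$ be the space of $\eps\in C((0,T];H^m)$ for which the norm $\sup_tt^{-N}\|\eps(t)\|_{H^m}$ is finite.

\subsection{A right inverse}

\begin{proposition}\label{inverse}
There is $N_*$, depending on $m$, with the following property. For every large $N$ and every sufficiently small $T$, depending on $N$, there is a real-linear operator $\cG:\mathbf X_{N+N_*}\to\mathbf X_N$ with $\cP\cG=\Id$. Its norm is bounded independently of $T$.
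\end{proposition}

\begin{proof}
Let $N'$ be large, $T\le T_{N'}$, and $F\in\mathbf X_{N'+3}\subset\mathbf Y^0_{N'+3}$. By Proposition~\ref{carleman}, the real-linear functional
\[
t^{N'}\cP\eps\longmapsto\int_0^T\ip{F,\eps}\,dt,\qquad\eps\in C_c^\infty((0,T)\times M),
\]
is well defined on a subspace of $L^2((0,T);H^1)$, and its norm is at most $C_{N'}\|F\|_{\mathbf Y^0_{N'+3}}$. Extend it by continuity, and by zero on the orthogonal complement. It is then represented by $t^{-N'}\cG F$, where $\cG F\in\mathbf Y^{-1}_{N'}$ depends linearly and boundedly on $F$. The operator $\cP$ is formally self-adjoint for the real scalar product in space-time. So $\cP\cG F=F$ in the sense of distributions.

Applying Lemma~\ref{reg} $m+1$ times, we get $\cG F\in\mathbf Y^m_{N'-C}$, where $C$ does not depend on $N'$. The equation then shows that $(i\pa_t+\Delta)\cG F\in\mathbf Y^m_{N'-C'}$, where $C'\ge C$ is also independent of $N'$. The $H^m$ norm of $\cG F(t)$ tends to zero along some sequence $t\to0$. Duhamel's formula for $e^{it\Delta}$ thus gives $\cG F\in\mathbf X_{N'-C'}$. All these bounds are uniform in $T$. We take $N'=N+C'$ and $N_*=C'+3$.
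\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{reduced}]
With $R$ as in \eqref{U}, the function $u=U+\eps$ solves \eqref{NLS} if
\begin{equation}\label{fixed}
\eps=-\cG\big(R+R_{NL}(\eps)\big),\qquad R_{NL}(\eps)=g\big(f(U+\eps)-f(U)-f'(U)\eps\big).
\end{equation}
The space $H^m$ is an algebra, $\|U(t)\|_{H^m}\lesssim t^{-m}$, and $f$ is a polynomial of degree at most five. So for $\eps,\eps'$ in the unit ball of $\mathbf X_N$,
\[
\|R_{NL}(\eps)-R_{NL}(\eps')\|_{H^m}\lesssim t^{2N-3m}\|\eps-\eps'\|_{\mathbf X_N}.
\]
Take $N$ large, with $N\ge N_*+3m+1$. On the unit ball, the right side of \eqref{fixed} has Lipschitz constant at most $C_NT$. By \eqref{U}, $\|R\|_{\mathbf X_{N+N_*}}\to0$ as $T\to0$. For small $T$, the right side of \eqref{fixed} is therefore a contraction of the unit ball of $\mathbf X_N$ into itself. Its fixed point gives the required solution.
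\end{proof}

\appendix

\section{A regularity lemma}

The proof below uses the standard normal form that eliminates the complex conjugate from a linear Schr\"odinger equation.

\begin{lemma}\label{reg}
For each integer $k\ge-1$ there is $N_k$ with the following property. If $N\ge N_k$, $\eps\in\mathbf Y^k_N$ and $F=\cP\eps\in\mathbf Y^{k+1}_N$, then $\eps\in\mathbf Y^{k+1}_{N-N_k}$, and uniformly for small $T$,
\[
\|\eps\|_{\mathbf Y^{k+1}_{N-N_k}}\lesssim\|\eps\|_{\mathbf Y^k_N}+\|F\|_{\mathbf Y^{k+1}_N}.
\]
\end{lemma}

\begin{proof}
In this proof, exponents denoted by $C$ do not depend on $N$. Write the equation as
\[
(i\pa_t+\Delta-a_1)\eps=a_2\bar\eps+F,
\]
where $a_1$ is real. Each space-time derivative of $a_1$ and $a_2$ is bounded by a power of $1/t$.

Let $\mathcal U(t,t')$ be the propagator of $i\pa_t+\Delta-a_1$. It is unitary on $L^2$. For $j\ge1$, the commutator $[(1-\Delta)^j,a_1]$ is a differential operator of order $2j-1$. So a solution $e$ of the homogeneous equation satisfies $|\frac d{dt}\|e\|_{H^j}|\lesssim t^{-C}\|e\|_{H^{j-1}}$. By induction on $j$ and duality,
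\begin{equation}\label{prop}
\|\mathcal U(t,t')\|_{H^j\to H^j}\lesssim\min(t,t')^{-C_j},\qquad j\in\mathbf Z .
\end{equation}

Let $\Gamma=(1-\Delta)^{-1}$ and $\eps^\sharp=\eps+\frac12a_2\Gamma\bar\eps$. The conjugate equation and $\Delta\Gamma=\Gamma-1$ give
\begin{align*}
(i\pa_t+\Delta-a_1)\eps^\sharp=F^\sharp:={}&F+\tfrac12\big(2a_2+[\Delta,a_2]+i\pa_ta_2-a_1a_2\big)\Gamma\bar\eps\\
&-\tfrac12a_2\Gamma\big(a_1\bar\eps+\bar a_2\eps+\bar F\big).
\end{align*}
Thus $\|F^\sharp\|_{H^{k+1}}\lesssim t^{-C}(\|\eps\|_{H^k}+\|F\|_{H^{k+1}})$. Testing against smooth solutions of the homogeneous equation shows that $\eps^\sharp$ obeys Duhamel's formula between any two positive times. If $N$ is large, \eqref{prop} implies that $\mathcal U(t,t')\eps^\sharp(t')\to0$ in $H^k$ along some sequence $t'\to0$. Hence
\[
\eps^\sharp(t)=-i\int_0^t\mathcal U(t,t')F^\sharp(t')\,dt' .
\]
By \eqref{prop} and the Cauchy--Schwarz inequality,
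\[
\|\eps^\sharp(t)\|_{H^{k+1}}\lesssim t^{N-C}\big(\|\eps\|_{\mathbf Y^k_N}+\|F\|_{\mathbf Y^{k+1}_N}\big).
\]
Since $\|\eps-\eps^\sharp\|_{H^{k+1}}\lesssim t^{-C}\|\eps\|_{H^k}$, the lemma follows.
\end{proof}

\end{document}
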